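# Global stability in the boundary rigidity problem near the Euclidean metric

Claude

*Autonomous unpublished manuscript*

**Abstract.** Suppose the squared boundary distance function of a compact Riemannian manifold $M$ is $C^K$-close to that of a Euclidean, or almost Euclidean, strongly convex region. We prove that $M$ is $C^r$-close to that region, with a Lipschitz estimate. Nothing is assumed about the metric or the topology of $M$. This answers the global stability question left open by Ivanov. We also strengthen his Gromov–Hausdorff theorem: for simple manifolds with bounded boundary area, $C^0$-closeness of the boundary distances suffices, with a Hölder rate.

## 1. Introduction

Throughout, $M$ is a smooth, compact, connected Riemannian manifold with boundary, of dimension $n\ge2$. The restriction of its distance to $\partial M\times\partial M$ is $bd_M$, and $e$ is the Euclidean metric.

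### Known results

Burago and Ivanov [BI10] proved that a metric $C^2$-close to $e$ on a region $D$ is determined by its boundary distance function among all manifolds. Other uniqueness theorems include [PU], [SUV21] and, most recently, [HSS]. Outside a fixed conformal class, the stability results known to me are of two kinds.

* **Conditional estimates.** Wang [W] (near $e$) and Stefanov–Uhlmann [SU05] (near generic simple metrics) proved Hölder stability. The estimate in [SU05] is $\|g_2-\psi_*g_1\|_{C^2}\le C\|bd_{g_1}-bd_{g_2}\|_{C^0}^{\alpha}$ for any $\alpha<1$. Both metrics are assumed in advance to be $C^0$-close to the reference metric and bounded in $C^k$, with $k$ large. The related estimates in [BZ] and [SUV16] are also conditional.
* **Ivanov's theorem** [Iv, Theorem 1]. Let $D\subset\mathbb R^n$ be strictly convex. If $bd_M$ is $C^1$-close to $bd_D$ off the diagonal, then $M$ is Gromov–Hausdorff close to $D$. There is no a priori assumption on $M$, and no rate is given.

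Ivanov presents his theorem as a weak variant of the *global stability question*, which he leaves open. If $bd_g$ is close to $bd_e$ in a suitable topology, must $g$ be $C^r$-close to $e$, $r\ge2$, up to a diffeomorphism fixing the boundary, without further assumptions on $g$?

### New results

The answer is yes for strongly convex regions, at $e$ and at every nearby metric.

**Theorem 1.** *Let $D\subset\mathbb R^n$ be a compact convex region whose boundary is smooth with positive definite second fundamental form. There is $\varepsilon_D>0$ with the following property. Let $g_*$ be a smooth metric on $D$ with $\|g_*-e\|_{C^5}\le\varepsilon_D$, and let $r\ge2$ be an integer. Then there are $K=K(n,r)$ and $\eta_0,C>0$, depending only on $D,g_*,r$, such that the following holds. If $\partial M=\partial D$ and*
$$\|bd_M^2-bd_{g_*}^2\|_{C^K(\partial D\times\partial D)}\le\eta,\qquad 0<\eta\le\eta_0,$$
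*then there is a $C^{r+1}$ diffeomorphism $\psi:D\to M$, equal to the identity on the boundary, with*
$$\|\psi^*g_M-g_*\|_{C^r(D)}\le C\eta .$$

By interpolation, for each $\alpha<1$ one also gets $\|\psi^*g_M-g_*\|_{C^r}\le C\delta^\alpha$ whenever $\|bd_M-bd_{g_*}\|_{C^0}\le\delta$, $\delta>0$ is small, and $bd_M^2$ is bounded in $C^{K'}$ with $K'=K'(n,r,\alpha)$. This is the form of the conditional estimates, with the hypotheses on the unknown metric replaced by a bound on the data.

The second theorem concerns rough data. A *geodesic* has unit speed, unless stated otherwise, and meets the boundary at most at its endpoints.

**Theorem 2.** *Let $D\subset\mathbb R^n$ be a compact convex region with smooth boundary. Suppose $\partial M=\partial D$ and every geodesic starting on $\partial M$ is minimizing. Let $A$ be the area of $\partial M$ in the metric of $M$, and let $\delta=\|bd_M-bd_D\|_{C^0}\le1$. Let $\rho$ be the supremum of the lengths of geodesics starting tangentially to $\partial M$, with $\rho=0$ if there are none.*

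*(a) If $\rho=0$, for instance if $M$ is simple, then*
$$d_{GH}(M,D)\le C(D)\big(\delta+(A\delta)^{1/(n+1)}\big).$$

*(b) If $\partial D$ contains no segment, the same bound holds for any $\rho$, with $\delta$ replaced by $\omega(\delta+\rho)$. The function $\omega$ depends only on $D$, and $\omega(t)\to0$ as $t\to0$.*

Theorem 2(b) contains Ivanov's theorem. Under his hypotheses, geodesics from the boundary minimize, $A$ is bounded, and $\rho\to0$; see [Iv, Lemma 5.2, the paragraph after it, and the proof of Lemma 5.3]. I do not claim that $K$ or the exponent $1/(n+1)$ is optimal.

### Method

We replace Ivanov's comparison of volumes by a comparison of energies along geodesics. This idea comes from Burago and Ivanov's proof of the Hopf conjecture [BI94]. Applied to a projection of the type introduced in [BI10], it shows that a difference of boundary distance functions lies in the range of the linearized operator up to a *quadratic* error, however irregular $M$ is (Proposition 4). A Nash–Moser iteration then builds a controlled metric with exactly the given data. The iteration uses the ellipticity of the normal operator, as in [SU04].

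### Conventions

A *chord* is a geodesic with both ends on the boundary. Unit spheres carry probability measures and linear maps carry Hilbert–Schmidt norms, so $\int_{S_x}|Lv|^2dv=|L|^2/n$.

Chords carry the measure $d\mu=|\langle v,\nu\rangle|\,dv\,dp$. Here $\nu$ is the outer normal and $(p,v)$ is the initial vector or, equivalently, the terminal vector. *Santaló's formula* says that $\int d\mu(\gamma)\int F(\gamma')\,dt$ equals the Liouville integral of $F$ over the unit vectors tangent to chords.

We also use *Croke's inequality* [Cr, Proposition 14], in the form given in [Iv, §2.3]. If a ball of radius $t$ misses $\partial M$ and all geodesics in it minimize, then its volume is at least $c(n)t^n$.

## 2. Proof of Theorem 2

Every geodesic from the boundary extends to a chord, of length at most $\operatorname{diam}D+1$. Put $M'=\{x:\operatorname{dist}(x,\partial M)>\rho\}$.

For $x\in M'$, consider the directions at $x$ whose geodesics reach $\partial M$. This set is nonempty. It is closed because the lengths are bounded, and open because these geodesics arrive transversally. Hence every unit vector over $M'$ is tangent to a chord.

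Let $\delta'\ge\delta+\rho$ bound the time that a chord spends outside $M'$. In case (a), take $\delta'=\delta$. In case (b), suppose the chord from $p$ to $q$ passes within $\rho$ of $z\in\partial M$. Then
$$|p-z|+|z-q|\le|p-q|+2\rho+3\delta .$$
By strict convexity and compactness, $z$ is uniformly close to $p$ or $q$ when $\delta+\rho$ is small. So we may take $\delta'=\omega(\delta+\rho)$.

Following [Iv], for $s\in S^{n-1}$ put
$$u_s(x)=\min_{p\in\partial M}\big(s\cdot p+d_M(p,x)\big).$$
This function is 1-Lipschitz, and $s\cdot q-\delta\le u_s(q)\le s\cdot q$ on $\partial M$. For an orthonormal basis $b$, put $P_b=\sum u_{b_i}b_i$. Then $|dP_b|^2\le n$ almost everywhere, and $|P_b-\mathrm{id}|\le C\delta$ on $\partial M$.

Let $\gamma$ be a chord of length $\ell$ and let $c=P_b\circ\gamma$. We have $|c(\ell)-c(0)|\ge\ell-C\delta$. Using $t^2/\ell\ge2t-\ell$, we get
$$J_b(\gamma):=\int_0^\ell\Big|c'-\frac{c(\ell)-c(0)}\ell\Big|^2dt\le\int_0^\ell(|c'|^2-1)\,dt+C\delta .$$
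Integrate with Santaló's formula. The vectors over $M'$ contribute $\int_{M'}(|dP_b|^2/n-1)\le0$. Therefore
$$\int J_b\,d\mu\le CA\delta'.\tag{2.1}$$

Let $b,b'$ be two bases, and suppose $T=|P_b(x)-P_{b'}(x)|$ exceeds a large multiple of $\delta'$. The two maps are $\sqrt n$-Lipschitz and agree up to $C\delta$ on $\partial M$. So the ball $U$ of radius $cT$ about $x$ lies in $M'$, and $|P_b-P_{b'}|\ge T/2$ on $U$.

By Croke's inequality, $\operatorname{vol}U\ge c'T^n$. A chord spends time at most $2cT$ in $U$, so the chords meeting $U$ have measure at least $c''T^{n-1}$. On each of them, Cauchy–Schwarz gives $T^2\le C(J_b+J_{b'})$. By (2.1), $T^{n+1}\le CA\delta'$.

Fix one basis, call its map $P$, and put $T_0=\delta'+(A\delta')^{1/(n+1)}$. Every unit vector belongs to some basis, so
$$|u_s-s\cdot P|\le CT_0\quad\text{on }M,\text{ for all }s.\tag{2.2}$$
In particular $|Px-Py|\le d_M(x,y)+CT_0$.

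We claim that also $|Px-Py|\ge d_M(x,y)-CT_0$. If $x,y\notin M'$, this follows by passing to nearest boundary points.

Suppose instead that $x\in M'$. A shortest path from $x$ to $y$ is $C^1$ (see [Iv, §5]). It cannot meet $\partial M$ before $y$, since the first contact would be tangential. So it is part of a chord through $p,x,y,q$, in this order. For $s=(q-p)/|q-p|$ we have $u_s(q)-u_s(p)\ge d_M(p,q)-2\delta$. Since $u_s$ is 1-Lipschitz, $u_s(y)-u_s(x)\ge d_M(x,y)-2\delta$. Now (2.2) gives the claim.

Finally, $u_s\ge\min_{z\in D}s\cdot z$ for every $s$. By (2.2) and convexity, $P(M)$ lies within $CT_0$ of $D$. By degree mod 2, $P(M)$ contains every point of $D$ farther than $C\delta$ from $\partial D$. The remaining points of $D$ lie within $C\delta$ of $P(\partial M)$. Hence $d_{GH}(M,D)\le CT_0$. ∎

## 3. Theorem 1: reduction to a Euclidean collar

Let $B_R$ be the closed ball of radius $R$ about $0$. Put $B=B_3$ and $\Gamma=\partial B\times\partial B$. Let $\Gamma_0\subset\Gamma$ be the set of pairs whose segment meets $B_{5/2}$. It is compact and misses the diagonal.

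A small number $\varepsilon=\varepsilon(n)$ will be fixed in §4. If $\|g-e\|_{C^5(\mathbb R^n)}\le\varepsilon$, the exponential maps of $g$ are $C^4$-close to the Euclidean ones on all the bounded regions we use. In particular, geodesics there are unique minimizers.

After scaling and translating, $0\in\operatorname{int}D$ and $D\subset B_{1/2}$. Choose $\varepsilon_D$ so that $\partial D$ is strictly convex for $g_*$, and so that $g_*$ extends smoothly to $\mathbb R^n$ with $g_*=e$ outside $B_1$ and $\|g_*-e\|_{C^5}\le\varepsilon/2$.

Call a compact manifold $X$ *admissible* if:

* a neighbourhood of $\partial X=\partial B$ is the Euclidean shell $B\setminus B_1$;
* every geodesic extends to a chord;
* the map from the initial vector of a chord to its endpoints is a diffeomorphism onto $\Gamma\setminus\mathrm{diag}$.

Then all chords minimize, any two points lie on a chord, and $d_X$ is smooth on $\Gamma\setminus\mathrm{diag}$.

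**Proposition 3.** *For every $l$ there is $K$ such that the following holds under the hypothesis of Theorem 1, with $\eta_0$ small. There is a smooth metric $\hat g$ on $\mathbb R^n$, equal to $e$ outside $B_1$, such that $X=M\cup(B\setminus\operatorname{int}D,\hat g)$ is a smooth admissible manifold and*
$$\|\hat g-g_*\|_{C^l}+\|d_X-d_{g_*}\|_{C^l(\Gamma)}\le C\eta .$$

**Proof.** In this proof, "close" means "within $C\eta$ in $C^j$, where $j$ can be prescribed by taking $K$ large". Put $G=bd_M^2$.

*Step 1: the boundary jet.* Its determination by $G$ is known [LSU]. We need an estimate free of a priori bounds.

In boundary normal coordinates, write $g_M=dt^2+h(t)$ with Taylor series $h(t)\sim\sum t^jh_j$. The second fundamental form is $\mathrm{II}=-h_1/2$. Extend $h(t)$ smoothly to small $t<0$, and let $\tilde d$ be the distance of the extension.

Let $x(s)$ be the $h_0$-geodesic of $\partial M$ with initial velocity $v\neq0$. Let $a_j(v)$ be the coefficient of $s^j$ in the Taylor series of $\tilde d(x(0),x(s))^2$. Parametrize the geodesic from $x(0)$ to $x(s)$ in the extension by $u\in[0,1]$. Its tangential velocity is $x'=sv+O(s^2)$. The equation $t''=\frac12\partial_th(x',x')$ gives
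$$t(u)=\tfrac12s^2\,\mathrm{II}(v,v)\,u(1-u)+O(s^3).\tag{3.1}$$

Interpolate linearly between $h(t)$ and $\sum_{i<j}t^ih_i$. The derivative of the squared distance is the integral of the variation of the metric along the connecting geodesic. So (3.1) gives
$$a_4=-\tfrac1{12}\mathrm{II}(v,v)^2,\qquad a_{2j+2}=c_j\,\mathrm{II}(v,v)^j\,h_j(v,v)+p_j\quad(j\ge2).\tag{3.2}$$
Here $c_j=2^{-j}\int_0^1u^j(1-u)^jdu>0$, and $p_j$ is the corresponding coefficient for the truncated metric. Taylor coefficients of a squared distance at the diagonal are universal polynomials in the inverse metric and the derivatives of the metric. Hence $p_j$ is a universal polynomial in $v$, $h_0^{-1}$ and finitely many derivatives of $h_0,\dots,h_{j-1}$.

Near the diagonal, $\tilde d\le bd_M\le d_{\partial M}$. So the Hessian of $G$ determines $h_0$, which is therefore close to the boundary metric of $g_*$. Moreover,
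$$G(x(0),x(s))=|v|^2s^2-\tfrac1{12}\kappa(v)s^4+O(s^5),\qquad\kappa(v)\le\mathrm{II}(v,v)^2.$$
On unit vectors, $\kappa$ is close to its value for $g_*$, which is positive. Thus $\mathrm{II}(v,v)$ never vanishes. It has constant sign because $\partial D$ is connected.

If this sign were negative, $t$ would be convex along geodesics near $\partial M$. Short minimizers between boundary points would then stay in $\partial M$, forcing $\kappa=0$. So $\partial M$ is strictly convex, and $G=\tilde d^2$ near the diagonal.

Now (3.2) expresses each $h_j$, recursively, as a smooth function of finitely many derivatives of $G$. Hence any prescribed number of the $h_j$ are close to those of $g_*$.

*Step 2: the metric $\hat g$.* In its own normal coordinates, write $g_*=dt^2+h^*(t)$ for $|t|<t_0$, with $t_0$ small. Let $T(t)$ be the Taylor polynomial of $h-h^*$ of a large degree $j$. Let $\zeta\in C_c^\infty(-1,1)$ equal $1$ near $0$, and set
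$$\hat g=g_*+\zeta(t/t_0)\,T+\zeta(t/t_1)\,(h-h^*-T).$$
The last term tends to $0$ in $C^j$ as $t_1\to0$. Choose $t_1$, depending on $M$, so that its norm is at most $\eta$. Then $\hat g$ is close to $g_*$. Also, $M$ and $(D,\hat g)$ have isometric collars, so $X$ is smooth. The width of these collars will not enter any estimate.

*Step 3: the scattering map of $M$.* Write unit vectors over $\partial M$ as $(p,\xi,\sigma)$, with tangential part $\xi$ and inward normal component $\sigma$. Put $\Sigma_\pm=\{\pm\sigma\ge0\}$. Radial projection identifies these spaces with those of $g_*$.

Parametrize pairs $(p,q)$ by the initial vector $w=(p,\xi_*,\sigma_*)\in\Sigma_+$ of the $g_*$-chord of $D$ from $p$ to $q$. By strict convexity and the implicit function theorem, $q$ is smooth in $w$ up to $\partial\Sigma_+$, and the length of the chord is a smooth positive multiple of $\sigma_*$.

As functions of $w$, $G$ vanishes to second order on $\partial\Sigma_+$, and $\nabla_pG$, $\nabla_qG$ vanish there. Each division by $\sigma_*$ costs one derivative. So $G/\sigma_*^2$ and $\nabla G/\sigma_*$ are close to their counterparts for $g_*$, and the first is bounded below.

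A shortest path in $M$ from $p$ to $q\ne p$ is a chord. By the first variation formula, its initial vector has $\xi=-\nabla_pG/(2\sqrt G)$. So $\xi$ extends to $\Sigma_+$ and is close to $\xi_*$. By (3.1), $\sigma^2=1-|\xi|^2$ vanishes to second order on $\partial\Sigma_+$. Thus $\sigma^2/\sigma_*^2$ is close to $1$, and $\sigma$ is close to $\sigma_*$.

Consequently $w\mapsto(p,\xi,\sigma)$ is close to the identity and preserves $\partial\Sigma_+$. It is therefore a diffeomorphism of $\Sigma_+$. In particular, every geodesic from $\partial M$ minimizes. By the first argument of §2, with $\rho=0$, every geodesic of $M$ extends to a chord.

Treating terminal vectors in the same way shows that the scattering map $\alpha_M:\Sigma_+\to\Sigma_-$ is close to that of $g_*$. This step also applies to $(D,\hat g)$. Hence $\Phi=\alpha_{\hat g}^{-1}\alpha_M$ is close to the identity. Because of the common collar, $\Phi$ equals the identity near $\partial\Sigma_+$.

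*Step 4: the chords of $X$.* Let $\mathcal G$ be the manifold of $\hat g$-chords of $B$, parametrized by initial vectors, so that $\mathcal G\subset\mathbb R^{2n}$. Let $\pi:\Sigma_+\to\mathcal G$ send a vector to the chord through it. It maps $\{\sigma>0\}$ diffeomorphically onto the set of chords meeting $\operatorname{int}D$.

A $\hat g$-geodesic of $B$ that leaves $D$ does not return. So every geodesic of $X$ extends to a chord, and the chord of $X$ that begins as $\pi(w)$ ends as $\pi(\Phi w)$.

We claim that $\pi\Phi\pi^{-1}$, extended by the identity, is close to the identity. Since $\pi$ preserves $\mu$, its Jacobian is $\sigma$ times a function that is bounded below and has bounded derivatives. By Cramer's rule, a fixed smooth vector field on $\mathcal G$ lifts to $\sigma^{-1}V$, where $V$ has bounded derivatives.

The function $\pi\Phi-\pi$ is $O(\eta)$ in $C^{2j}$ and vanishes near $\sigma=0$. By Taylor's formula, its derivatives of order $i\le2j$ are $O(\eta\sigma^{2j-i})$. Each application of $\sigma^{-1}V$ costs at most two powers of $\sigma$. This proves the claim in $C^j$.

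So the exit vector of a chord of $X$, as a function of its initial vector, is close to that for $(B,g_*)$. The two coincide for lines missing $B_1$. The endpoint map of $X$ is thus a small, compactly supported perturbation of a diffeomorphism, and $X$ is admissible.

By the first variation formula, the differential of $d_X-d_{g_*}$ is close to zero. The function itself vanishes off $\Gamma_0$, so it is close to zero too. ∎

## 4. The data are linear up to a quadratic error

In this section $X$ is admissible, and $g$ is a $C^5$ metric on $\mathbb R^n$ with
$$\|g-e\|_{C^5}\le\varepsilon,\qquad g=e\ \text{ outside }B_R,\qquad \tfrac32\le R\le2.\tag{4.1}$$
Put $f=d_X-d_g$ on $\Gamma$ and $\delta=\|f\|_{C^2}$. Note that $f=0$ off $\Gamma_0$.

For a symmetric 2-tensor $k$ supported in $B_{5/2}$, let $Ik(p,q)=\frac12\int k(c',c')\,dt$, where $c$ is the $g$-chord from $p$ to $q$. By Santaló's formula, the adjoint with respect to $\mu_g$ and $\operatorname{vol}_g$ is
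$$I^*w(y)=\tfrac12\int_{S_y}w^\sharp(\xi)\,\xi\otimes\xi\,d\xi ,$$
where $w^\sharp(\xi)$ is the value of $w$ on the $g$-chord through $\xi$. Duality defines $I$ on measures.

**Proposition 4.** *There are $\varepsilon,C>0$, depending only on $n$, such that the following holds if $\delta\le\varepsilon$. For each $\theta\ge100$ there is a symmetric-tensor-valued measure $k$, supported in $B_{R+1/\theta}$ and of total mass at most $C\theta^2\delta$, with*
$$|\langle f-Ik,w\rangle|\le C\theta^2\delta^2\|w\|_{C^1}\qquad\text{for all }w\in C^1(\Gamma).$$
*If $\delta=0$, there is an isometry $X\to(B,g)$ equal to the identity on $B\setminus B_R$.*

**Proof.** Let $\gamma:[0,\ell]\to X$ be the chord from $p$ to $q$; then $\ell\le7$. Let $\bar\gamma:[0,\ell]\to B$ be the $g$-chord from $p$ to $q$, run at constant speed $d_g/\ell=1+O(\delta)$. By the first variation formula, the end velocities of $\gamma$ and $\bar\gamma$ differ by $O(\delta)$.

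In endpoint coordinates, $d\mu=c_n|\det\partial_p\partial_qd|\,dp\,dq$. Short chords are Euclidean, with $\ell=6|\langle v,\nu\rangle|$. Together with Santaló's formula, this gives
$$\mu_X=(1+O(\delta))\mu_g,\qquad\int\ell^{-1}d\mu_X\le C,\qquad\operatorname{vol}X\le C.$$

We will also use the following fact.

$(*)$ *If $\gamma(t)$ or $\bar\gamma(t)$ lies in $B\setminus B_R$, then both lie in $B\setminus B_1$, and $|\gamma-\bar\gamma|+|\gamma'-\bar\gamma'|\le C\delta$ at time $t$.*

Indeed, from time $t$ to one of its ends, that curve is a straight segment outside $B_R$. This segment is a geodesic of both metrics and stays at distance at least $1/2$ from $B_1$. The other curve has the same data at that end, up to $O(\delta)$.

*Step 1: a projection.* Put $R_1=10n+2$, and extend $X$ by $\mathbb R^n\setminus B$. For $s\in S^{n-1}$ let $\Pi_s=\{y:y\cdot s\le-R_1-1\}$, and set
$$u_s=\operatorname{dist}_X(\cdot,\Pi_s)-R_1-1,\qquad U_s=\operatorname{dist}_g(\cdot,\Pi_s)-R_1-1 .$$
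On $X$, the function $u_s$ is 1-Lipschitz and $|u_s|\le10$. On $B_{R_1}\times S^{n-1}$, both $U_s(y)-s\cdot y$ and $\nabla U_s(y)-s$ are $O(\varepsilon)$ in $C^4$.

So $s\mapsto\nabla U_s(y)$ is a diffeomorphism onto the $g$-unit sphere $S_y$. Let $\lambda(y,s)\,ds$ be the pullback of the measure on $S_y$, and put $Y_s=\lambda\nabla U_s$. Then $Y_s=s+O(\varepsilon)$ in $C^3$, and
$$n\int dU_s\otimes Y_s\,ds=\mathrm{Id},\qquad\operatorname{div}_gY_s=0.\tag{4.2}$$
The second identity is Liouville's theorem. Indeed, in the coordinates $(y,s)$ on the unit tangent bundle, the geodesic vector field is $(\nabla U_s,0)$ and the Liouville measure is $\lambda\,d\mathrm{vol}_g\,ds$.

For $x\in X$ and $y\in B_{R_1}$, define
$$F(x,y)=n\int\big(u_s(x)-U_s(y)\big)Y_s(y)\,ds .$$
As a function of $y$, this equals $n\int u_s(x)s\,ds-y+O(\varepsilon)$ in $C^2$. Hence $y\mapsto y+F(x,y)$ is a contraction of $B_{R_1}$. So $F(x,\cdot)$ has a unique zero $P(x)$, and $P:X\to B_{R_1}$ is $C$-Lipschitz.

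Put
$$\varphi_s=u_s-U_s\circ P,\qquad|\varphi|^2=\int\varphi_s^2\,ds,\qquad H=g_X-P^*g .$$
For almost every $x$, almost every $u_s$ is differentiable at $x$. At such a point, differentiate $F(x,P(x))=0$ covariantly. By (4.2),
$$T:=n\int du_s\otimes Y_s\,ds=(\mathrm{Id}-A)\,dP,\qquad\text{where }A=n\int\varphi_s\nabla Y_s\,ds .$$
Here $|A|\le C\varepsilon|\varphi|$, and $\operatorname{tr}A=0$ by (4.2). Expanding a square, with norms taken in $g_X$ and $g$, gives
$$n\int|d\varphi_s|^2\lambda\,ds\le n-2\langle T,dP\rangle+|dP|^2=n-|dP|^2+2\operatorname{tr}\big(A(dP\,dP^*-\mathrm{Id})\big).$$
Since $|dP\,dP^*-\mathrm{Id}|=|H|$ and $n\lambda\ge1$, we obtain
$$|dP|^2-n+\int|d\varphi_s|^2ds\le C\varepsilon|\varphi||H|.\tag{4.3}$$

*Step 2: cancellation on the boundary.* Fix $q\in\partial B$. Let $s_g(p)$ and $s_X(p)$ be the initial directions of the two chords from $p$ to $q$. The map $s_g$ is a $C^1$-small perturbation of $(q-p)/|q-p|$, supported where $(p,q)\in\Gamma_0$. So it is a bijection onto $\{s:s\cdot q>0\}$ with Lipschitz inverse. Also $|s_X-s_g|\le C\delta$, and $s_X=s_g$ off $\Gamma_0$. Hence $s_X$ takes values in the same hemisphere.

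In either metric, a shortest path from $\Pi_s$ to $q$ starts as a straight line with direction $s$. Either $q$ is its first point in $B$, which forces $s\cdot q\le0$, or it ends with a chord of initial direction $s$, which forces $s\cdot q>0$.

* If $s\cdot q\le0$, then $u_s(q)=U_s(q)$ and $\nabla U_s(q)=s$.
* If $s\cdot q>0$, let $p$ and $p'$ be the entry points for $g$ and $X$. Then $s_g(p)=s=s_X(p')$, so $|p-p'|\le C\delta$. Using each entry point as a competitor for the other metric gives $f(p',q)\le u_s(q)-U_s(q)\le f(p,q)$.

In the second case, therefore,
$$u_s(q)-U_s(q)=f(p,q)+O(\delta^2),$$
and $\nabla U_s(q)$ is the terminal vector of the $g$-chord from $p$ to $q$.

It follows that $F(q,q)=O(\delta)$ and $\partial_yF(q,q)=-\mathrm{Id}+O(\delta)$. So $Z(q):=P(q)-q$ satisfies $Z(q)=F(q,q)+O(\delta^2)$. In particular, $Z$ and $\varphi_s$ are $O(\delta)$ on $\partial B$. Expressing $\mu_g$ through terminal vectors, we get
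$$\frac1n\int_{\partial B}Z\cdot\nu=\int_{\partial B}\int(u_s-U_s)(\nabla U_s\cdot\nu)\,\lambda\,ds\,dq+O(\delta^2)=\int f\,d\mu_g+O(\delta^2).\tag{4.4}$$

Put $\hat\ell=d_g(Pp,Pq)$, and let $v_p,v_q$ be the unit end velocities of the $g$-chord from $p$ to $q$. Then
$$\hat\ell-\ell=-f+Z(q)\cdot v_q-Z(p)\cdot v_p+O(\delta^2/\ell).$$
For $\ell\ge C\delta$ this is Taylor's formula. For smaller $\ell$ it holds because all terms are $O(\delta)$.

The $\mu_g$-integral of the two terms containing $Z$ is
$$\int_{\partial B}\int_{S^{n-1}}(Z\cdot v)(v\cdot\nu)\,dv\,dq=\frac1n\int_{\partial B}Z\cdot\nu .$$
By (4.4) this cancels the integral of $-f$, up to $O(\delta^2)$. Replacing $\mu_g$ by $\mu_X$ costs another $O(\delta^2)$. Thus
$$\int(\hat\ell-\ell)\,d\mu_X=O(\delta^2).\tag{4.5}$$

*Step 3: the energy estimate.* Let $c_0:[0,\ell]\to\mathbb R^n$ be a constant-speed $g$-geodesic of length at most $8$, and let $c$ be a Lipschitz curve with the same ends. Then
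$$\tfrac12\int|c'-c_0'|^2\le\int|c'|_g^2-\int|c_0'|_g^2\le2\int|c'-c_0'|^2.\tag{4.6}$$
To see this, expand in $z=c-c_0$. The linear terms integrate to zero. The remainder is $|z'|^2+O(\varepsilon)(|z'|^2+|c_0'|^2|z|^2)$, and $\int|z|^2\le\ell^2\int|z'|^2$.

Now take $c=P\circ\gamma$. For $v=\gamma'(t)$, define almost everywhere
$$a(v)=\delta+|c(t)-\bar\gamma(t)|+|c'(t)-\bar\gamma'(t)|,\qquad\bar a(x)^2=\int_{S_x}a^2\,dv .$$
Then $a\le C$. Since $\bar\gamma$ has speed $1+O(\delta)$, we have $|H(v,v)|\le Ca(v)$, and hence $|H|\le C\bar a$. Put
$$E=\int_X\bar a^2,\qquad W=\int_X\int|d\varphi_s|^2ds .$$

Let $c_0:[0,\ell]\to\mathbb R^n$ be the $g$-geodesic from $Pp$ to $Pq$. Then $|c_0-\bar\gamma|\le C\delta$ and $|c_0'-\bar\gamma'|\le C\delta/\ell$. Its energy is $\hat\ell^2/\ell\ge2\hat\ell-\ell$. So (4.6) gives
$$\int_\gamma a^2\le\frac{C\delta^2}{\ell}+C\Big(\int_0^\ell(|c'|_g^2-1)\,dt-2(\hat\ell-\ell)\Big).$$
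Integrating over chords and using (4.5) and (4.3), we obtain
$$E+W\le C\delta^2+C\varepsilon\int_X(|\varphi|^2+|H|^2).$$

We know that $\int|H|^2\le CE$. Along almost every chord, $\varphi_s^2\le C\delta^2+C\int_\gamma|d\varphi_s|^2$. By Santaló's formula, $\int|\varphi|^2\le C(\delta^2+W)$. For small $\varepsilon$ these terms can be absorbed, and
$$E\le C\delta^2.\tag{4.7}$$

If $\delta=0$, then $P\circ\gamma=\bar\gamma$ for almost every chord, hence for every chord by continuity. Any two points of $X$ lie on a chord, so $P$ is an isometry onto $(B,g)$. By $(*)$, it is the identity on $B\setminus B_R$.

*Step 4: the measure $k$.* Put $R'=R+1/\theta$. Let $\chi$ be a cutoff on $X$, supported in $B\setminus B_R$ and equal to $1$ on $B\setminus B_{R'}$, with $|d\chi|\le C\theta$. Set
$$\tilde P=P-\chi\,(P-\mathrm{id}),\qquad\tilde H=g_X-\tilde P^*g .$$
Then $\tilde H=0$ on $B\setminus B_{R'}$.

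On $B\setminus B_R$, $(*)$ gives $|Px-x|+|dP\,v-v|\le Ca(v)$. So the curve $\tilde c=\tilde P\circ\gamma$, which joins $p$ to $q$, satisfies $|\tilde c-\bar\gamma|+|\tilde c'-\bar\gamma'|\le C\theta a$. It follows that $|\tilde H(v,v)|\le C\theta^2a(v)$.

Apply (4.6) to $\tilde c$ and $\bar\gamma$. The energy of $\bar\gamma$ is $\ell-2f+f^2/\ell$, and $f^2/\ell\le C\delta^2\ell$. Hence
$$f(p,q)=\tfrac12\int_0^\ell\tilde H(\gamma',\gamma')\,dt+O\Big(\theta^2\int_\gamma a^2\Big).\tag{4.8}$$

Let $x\in X':=X\setminus(B\setminus B_{R'})$, and let $y(x)$ be the point of $B_{R'}$ nearest to $P(x)$. If $\gamma(t)=x$, then $(*)$ shows that $\bar\gamma(t)$ lies within $C\delta$ of $B_{R'}$. So $|y(x)-P(x)|\le C\bar a(x)$.

By polar decomposition and the bound $|H|\le C\bar a$, there is a measurable family of linear isometries $O_x:T_xX\to(T_{y(x)}\mathbb R^n,g)$ with $|O_x-dP|\le C\bar a(x)$. For $v=\gamma'(t)\in S_x$, the vector $(y(x),O_xv)$ lies within $C(a(v)+\bar a(x))$ of the unit tangent of $\bar\gamma$ at time $t$. Therefore
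$$|w(p,q)-w^\sharp(O_xv)|\le C\|w\|_{C^1}\big(a(v)+\bar a(x)\big).\tag{4.9}$$

Define $k$ by
$$\langle k,\Psi\rangle=\int_{X'}\big\langle(O_x)_*\tilde H,\Psi(y(x))\big\rangle\,d\mathrm{vol}_X .$$
By (4.7), its mass is at most $C\theta^2\int\bar a\le C\theta^2\delta$. Also
$$\langle k,I^*w\rangle=\tfrac12\int_{X'}\int_{S_x}w^\sharp(O_xv)\,\tilde H(v,v)\,dv\,d\mathrm{vol}_X .$$
Multiply (4.8) by $w$ and integrate against $\mu_X$. By Santaló's formula and (4.9),
$$\int fw\,d\mu_X=\langle k,I^*w\rangle+O(\theta^2E\|w\|_{C^1}).$$
Now use (4.7) and $\mu_X=(1+O(\delta))\mu_g$. ∎

## 5. Regularity of $k$ modulo potential tensors

Fix a sequence $(A_j)$, and let $\theta\ge100$. Call a smooth metric $g$ satisfying (4.1) *$\theta$-regular* if
$$\|g-e\|_{C^{5+j}}\le A_j\theta^j\qquad\text{for all }j\ge1.$$
Constants may now depend on $(A_j)$ and on the orders of the norms, but not on $g$ or $\theta$. Call a function *slow* if, for each $j$, its derivatives of order $j$ are $O(\theta^j)$.

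We use the standard tame estimates for compositions, inverses and flows [Ha, Part II]. On bounded regions, they bound the $C^j$ norms of the geodesic flow and of $(x,y)\mapsto\exp_x^{-1}y$ by $C_j(1+\|g\|_{C^{j+1}})$. So these maps, and their derivatives up to order three, are slow. Consequently the following are slow: $d_g$ and the density of $\mu_g$ on $\Gamma_0$, and the endpoints of the chord through a vector over $B_{5/2}$.

Write $\|\cdot\|_s$ for the $H^s$ norm on $\mathbb R^n$ or $\Gamma$. For an integer $s\ge0$ put $\|u\|_{s,\theta}^2=\sum_{j\le s}\theta^{-2j}\|\nabla^ju\|_{L^2}^2$, and let $\|\cdot\|_{-s,\theta}$ be the dual norm. Then
$$\|u\|_{s,\theta}\le\|u\|_s\le\theta^s\|u\|_{s,\theta},\qquad\|u\|_{-s}\le\|u\|_{-s,\theta}\le\theta^s\|u\|_{-s}.$$

Fix $\chi\in C_c^\infty(\operatorname{int}B_{5/2})$ equal to $1$ on $B_{9/4}$. The operators $I\chi$ and $\chi I^*$ are uniformly bounded in every norm $\|\cdot\|_{s,\theta}$. For $s\ge0$, differentiate under the integral and use Cauchy–Schwarz and Santaló's formula. For $s<0$, use duality.

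Put $m=n+2$. Then $H^m(\Gamma)\subset C^2(\Gamma)$, and finite measures on $\mathbb R^n$ lie in $H^{-m}$. From now on, $b$ denotes exponents that depend **only on $n$**.

**Lemma 5.** *Let $g$ be $\theta$-regular, $\delta\le\varepsilon$ and $L\ge m$. There is a symmetric tensor distribution $\tilde k=k_1+k_2$, supported in $B_{R+2/\theta}$, with*
$$\|\tilde k\|_{-m}\le C\theta^b\delta,\qquad\|f-I\tilde k\|_{-m}+\|k_2\|_{-m-1}\le C\theta^b\delta^2,\qquad\|k_1\|_L\le C\theta^{b+L}\|f\|_{L+1,\theta}.$$

**Proof.** We follow the parametrix construction of [SU04], keeping track of $\theta$. Let $c_v$ be the $g$-geodesic with initial vector $v$. The operator $N=I^*I$ is
$$Nk(x)=\tfrac12\int_{S_x}v\otimes v\int_0^\infty k(c_v',c_v')\,dt\,dv .$$
Substitute $y=\exp_x(tv)$. By Taylor's formula, $\exp_x^{-1}y$ and $-\exp_y^{-1}x$ are obtained from $y-x$ by slow matrices close to the identity. So $N$ has kernel $\mathcal K(x,y,y-x)$, where $\mathcal K(x,y,z)$ is homogeneous of degree $1-n$ in $z$ and
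$$\partial_{x,y}^\alpha\partial_z^{\alpha'}\mathcal K=O(\theta^{|\alpha|})\quad\text{on }|z|=1 .$$
This holds uniformly for all $x,y\in\mathbb R^n$ with $|x-y|\le6$.

Dilate the coordinates by $\theta$, keeping the components of tensors unchanged. The norms $\|\cdot\|_{s,\theta}$ become the usual $H^s$ norms, up to a common factor. The metric now has uniformly bounded derivatives of each order, and $\theta N$ has kernel $\mathcal K(x/\theta,y/\theta,y-x)$.

Cut this kernel off smoothly to $|x-y|\le1$, and call the resulting operator on $\mathbb R^n$ $N_0$. Then
$$\theta\chi N\chi=\chi N_0\chi+N_\infty .$$
The kernel of $N_\infty$ has uniformly bounded derivatives of each order and is supported in $|x|,|y|\le3\theta$. So its norm between any two given Sobolev spaces is $O(\theta^n)$.

Taking the Fourier transform in $y-x$ shows that $N_0$ is a pseudodifferential operator whose symbol lies in a bounded subset of $S^{-1}_{1,0}$. Its principal symbol is the quadratic form
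$$k\mapsto c\,|\xi|^{-1}\int_{S_x\cap\ker\xi}|k(v,v)|^2dv,\qquad c>0 .$$
This form vanishes only when $k$ restricts to zero on $\ker\xi$. The symbol of the divergence annihilates $k$ only when $k(\xi^\sharp,\cdot)=0$. Together these conditions force $k=0$. So the pair $(N_0,\operatorname{div})$ has uniformly injective principal symbol. The operator $\operatorname{div}\nabla^{\rm sym}$ on 1-forms is also uniformly elliptic, where $\nabla^{\rm sym}$ is the symmetrized covariant derivative.

The parametrix construction [Hö, §18.1] is uniform over bounded, uniformly elliptic families. It gives operators $Q_0,Q_1,Q_2$ of orders $-2,1,-1$, and operators $\mathcal R_0,\mathcal R_1$ of order $-\infty$, all with uniform Sobolev bounds, such that
$$\operatorname{div}\nabla^{\rm sym}Q_0=1-\mathcal R_0,\qquad1=Q_1N_0+Q_2\operatorname{div}+\mathcal R_1 .$$
We may take the kernel of $Q_0$ to be supported in $|x-y|\le1$.

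Take $k$ from Proposition 4 and set $\tilde k=k-\nabla^{\rm sym}Q_0\operatorname{div}k$. In the original coordinates, $\tilde k$ is supported in $B_{R+2/\theta}$, and $\|\tilde k\|_{-m,\theta}\le C\theta^{m+2}\delta$. We have $\operatorname{div}\tilde k=\mathcal R_0\operatorname{div}k$. We also have $I\tilde k=Ik$, since $I$ annihilates symmetrized derivatives of compactly supported 1-forms.

Since $\chi=1$ near the supports of $\tilde k$ and $N_0\tilde k$, we get $N_0\tilde k=\theta\chi I^*Ik-N_\infty\tilde k$. Thus $\tilde k=k_1+k_2$, where
$$k_1=\theta Q_1\chi I^*f-Q_1N_\infty\tilde k+Q_2\mathcal R_0\operatorname{div}k+\mathcal R_1\tilde k,\qquad k_2=-\theta Q_1\chi I^*(f-Ik).$$

Proposition 4 gives $\|f-Ik\|_{-m}\le C\theta^2\delta^2$. Hence $\|k_2\|_{-m-1,\theta}\le C\theta^{m+3}\delta^2$. Finally,
$$\|k_1\|_{L,\theta}\le C\theta\|f\|_{L+1,\theta}+C\theta^{n+m+2}\delta,$$
and $\delta\le C\theta^m\|f\|_{L+1,\theta}$. ∎

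## 6. Proof of Theorem 1

**Parameters.** Let $b\ge2m$ be at least as large as each of the finitely many exponents called $b$ below. They depend only on $n$. Put
$$r'=r+5,\qquad\beta=4(b+r'),\qquad L=6\beta .$$

Let $S_\tau$ be convolution with $\tau^n\phi(\tau\,\cdot)$, where $\phi\in C_c^\infty(B_1)$ has integral $1$ and vanishing moments of orders $1,\dots,L$. For $\tau\ge1$, the operators $S_\tau$ are uniformly bounded on each $H^s$, and
$$\|S_\tau u\|_{C^i}\le C_i'\,\tau^{i+2m}\|u\|_{-m-1},\qquad\|u-S_\tau u\|_0\le C\tau^{-L}\|u\|_L.\tag{6.1}$$
Set $A_j=C_{5+j}'+\|g_*-e\|_{C^{5+j}}$. This fixes the constants of §5. The number $\eta_0$ is chosen last.

Take $X$ and $\hat g$ from Proposition 3 with $l=L+1$. After multiplying $\eta$ by a constant, $\|d_X-d_{g_*}\|_{C^{L+1}}\le\eta$. Define
$$\theta_0=100,\qquad\theta_1=\eta^{-1/\beta},\qquad\theta_{j+1}=\theta_j^{3/2}\quad(j\ge1),$$
and the radii $R^{(j)}=\frac32+\sum_{i<j}3/\theta_i$. For small $\eta$, all these radii are less than $2$, and $\theta_j/\theta_{j+1}\le\theta_{j+1}^{-1/3}$ for all $j\ge0$.

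**The iteration.** Starting from $g_0=g_*$, we construct $\theta_j$-regular metrics $g_j$, Euclidean outside $B_{R^{(j)}}$, such that $f_j=d_X-d_{g_j}$ satisfies
$$\delta_j:=\|f_j\|_{C^2}\le\theta_{j+1}^{-\beta}.\tag{6.2}$$
This holds for $j=0$. Note that $\theta_j$-regularity alone implies
$$\|f_j\|_{L+1,\theta_j}\le C,\tag{6.3}$$
because $d_{g_j}-d_{g_*}$ is slow and $d_X-d_{g_*}$ is bounded in $C^{L+1}$.

Given $g_j$, write $\theta=\theta_j$ and $\tau=\theta_{j+1}$. Take $\tilde k=k_1+k_2$ from Lemma 5 and set
$$\Delta_j=S_\tau\tilde k,\qquad g_{j+1}=g_j+\Delta_j .$$
By (6.1), (6.2) and the choice of $\beta$, for small $\eta$ and every $i$,
$$\|\Delta_j\|_{C^i}\le C\,C_i'\,\tau^{i+b}\delta_j\le C_i'\,\tau^{\,i-r'-2\beta/3}.\tag{6.4}$$
The constant $C$ does not depend on $i$. Summing (6.4) over the steps made so far shows that $g_{j+1}$ satisfies (4.1) with radius $R^{(j+1)}$ and is $\tau$-regular.

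The $t$-derivative of $d_{g_j+t\Delta_j}$ is $I_{g_j+t\Delta_j}\Delta_j$. For $0\le t\le1$, the chords move by $O(\|\Delta_j\|_{C^2})$ in $C^1$. Hence, with $I=I_{g_j}$ and an error uniform on $\Gamma$,
$$f_{j+1}=(f_j-I\tilde k)+I\chi(1-S_\tau)(k_1+k_2)+O(\|\Delta_j\|_{C^2}^2).$$
By Lemma 5 and (6.1)–(6.4),
$$\|f_{j+1}\|_{-m-1}\le C\tau^b\big(\delta_j^2+(\theta/\tau)^L\big)\le C\tau^{b-2\beta}.$$
On the other hand, (6.3) for $g_{j+1}$ gives $\|f_{j+1}\|_L\le C\tau^L$.

Interpolate between these two bounds with weight $t=(2m+1)/(L+m+1)$. Since $t\le1/10$ and $tL\le2m+1$,
$$\delta_{j+1}\le C\|f_{j+1}\|_m\le C\|f_{j+1}\|_{-m-1}^{1-t}\|f_{j+1}\|_L^t\le C\tau^{b-9\beta/5}\le\tau^{-3\beta/2}=\theta_{j+2}^{-\beta}.$$
The last inequality holds because $b\le\beta/4$ and $\tau\ge\theta_1$ is large. This completes the induction.

**The limit.** By (6.4),
$$\sum_{j\ge1}\|\Delta_j\|_{C^{r'}}\le C\theta_2^{-2\beta/3}=C\eta .$$
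For the first step, $\theta_0=100$ is fixed and $\|f_0\|_{L+1}\le C\eta$. So Lemma 5, (6.1) and the Sobolev embedding give
$$\|\Delta_0\|_{C^{r'}}\le C\|k_1\|_L+C\theta_1^{r'+2m}\|k_2\|_{-m-1}\le C\eta+C\theta_1^\beta\eta^2\le C\eta .$$
Thus $g_j$ converges in $C^{r'}$ to a metric $g_\infty$ that satisfies (4.1) with $R=2$, and
$$\|g_\infty-g_*\|_{C^{r'}}\le C\eta,\qquad d_{g_\infty}=d_X\ \text{ on }\Gamma .$$

The case $\delta=0$ of Proposition 4 gives an isometry $P:X\to(B,g_\infty)$ equal to the identity on $B\setminus B_2$. An isometry is linear in normal coordinates, so $P$ is a $C^{r'-1}$ diffeomorphism.

**Fixing the boundary of $D$.** On $B\setminus\operatorname{int}D$ we have $P^*g_\infty=\hat g$. In terms of Christoffel symbols,
$$\partial_i\partial_jP^a=\Gamma(\hat g)_{ij}^c\,\partial_cP^a-\Gamma(g_\infty)^a_{cd}(P)\,\partial_iP^c\,\partial_jP^d .$$
Both metrics are within $C\eta$ of $g_*$ in $C^{r'}$, so the identity map solves this system up to $O(\eta)$. Gronwall's inequality along radial segments, starting from $B\setminus B_2$, gives $P-\mathrm{id}=O(\eta)$ in $C^1(B\setminus\operatorname{int}D)$. Differentiating the system gives the same bound in $C^{r+1}$.

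Extend $P-\mathrm{id}$ from $B\setminus\operatorname{int}D$ to $B$ with $C^{r+1}$ norm $O(\eta)$. This gives a diffeomorphism $Q$ of $B$ that agrees with $P$ on $B\setminus\operatorname{int}D$, so $Q(D)=P(M)$. The map $\psi=P^{-1}\circ Q:D\to M$ is the identity on $\partial D$, and
$$\|\psi^*g_M-g_*\|_{C^r(D)}=\|Q^*g_\infty-g_*\|_{C^r(D)}\le C\eta .\qquad∎$$
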